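\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\ce}[1]{\widetilde{#1}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

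\title{An integral Shimura correspondence from the Weil representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A quadratic twist of the Weil representation is shown to give Morita equivalences over $\overline\Z[1/2p]$ between blocks, of arbitrary depth, of the $p$-adic metaplectic group $\ce\Sp_{2n}(F)$ and of the two forms of $\SO_{2n+1}(F)$. They extend the Hecke algebra isomorphism of Gan--Savin, Wood and Takeda--Wood. The only blocks not reached are those whose inertial parameter contains every quadratic character. If $[F:\Q_2]=d$ and $n<2^{d+1}$, there are no such blocks, and the full categories are equivalent.
\end{abstract}

\maketitle

\section*{Introduction}

Let $F$ be a finite extension of $\Q_p$, let $G=\ce\Sp_{2n}(F)$ be the metaplectic double cover, and let $H^+$ and $H^-$ be the split and nonsplit forms of $\SO_{2n+1}(F)$.

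For odd $p$, Gan and Savin \cite{GS2} identified the Hecke algebras of two types in the Weil representation with the Iwahori-Hecke algebras of $H^\pm$. Wood \cite{Wood} did this for the even type over $\Q_2$, and Takeda and Wood \cite{TW} for both types over every $F$. Heiermann and Wu \cite{HW} have since matched all Bernstein blocks of $G$ with those of $H^\pm$. These results concern complex representations, and they are proved by comparing presentations of algebras. Over a ring of algebraic integers, a block is glued from several Bernstein blocks, often including supercuspidal ones, and no such presentation is available.

The theta correspondence also matches the irreducible complex representations of these groups \cite{GS1}. Mesland and \c{S}eng\"un \cite{MS} showed that its tempered part comes from a Morita equivalence of $C^*$-algebras, and Trias \cite{Trias} proved Howe duality modulo all but finitely many primes. The theta correspondence is not an equivalence of smooth categories, however: it carries the Steinberg representation of $\SO_3$ to a supercuspidal representation. Chen and Li \cite{CL2}, who computed how it differs from the correspondence of \cite{TW} on parameters, remark that no link between the two constructions is apparent.

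It is shown here that a quadratic twist removes this defect, even integrally. Over a $\overline\Z[1/2p]$-algebra $\Lambda$, the categories of smooth representations (genuine, in the case of $G$) decompose according to the restriction $\varrho$ of the Langlands parameter to the pro-$\{2,p\}$ part of inertia. Suppose that some quadratic character $\chi$ of $F^\times$ does not occur in $\varrho$. The main result, Theorem \ref{main}, is that the Weil representations for the two quadratic spaces of dimension $2n+1$ and discriminant $\chi$, twisted by $\chi$ of the spinor norm, induce an equivalence
$$\Rep_\Lambda(H^+)_\varrho\times\Rep_\Lambda(H^-)_\varrho\;\cong\;\Rep_\Lambda(G)_\varrho .$$
There is no restriction on $p$ or on the depth, and $\Lambda$ may be $\overline\Z_\ell$ or $\overline\F_\ell$ for any prime $\ell\nmid 2p$, banal or not. The trivial parameter $\varrho$ is always allowed, and on the complex Iwahori block of $H^+$ the equivalence is that of \cite{TW}. If $[F:\Q_2]=d$ and $n<2^{d+1}$, every $\varrho$ is allowed, so that
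$$\Rep_\Lambda(H^+)\times\Rep_\Lambda(H^-)\;\cong\;\Rep_\Lambda(G).$$
One would like this last statement for all $F$ and $n$. The factors for which $\varrho$ contains every quadratic character are not treated in this paper.

The proof rests on the fact that an element of order $\ell$ in one member of the dual pair fixes a smaller dual pair, in which $\varrho$ cannot occur. This makes the $\varrho$-part of the Weil representation flat, and its matrix coefficients then generate both Hecke algebras. Several ideas are borrowed. The passage from projectivity to an integral Morita equivalence is modelled on Brou\'e's theorem for finite groups \cite{Broue}, and the dimension shifting on work of Chan and Savin \cite{CS}. The use of matrix coefficients as a Morita context, through the inner product formula of Gan and Ichino \cite{GI}, is taken from \cite{MS}. The principle that complex theta lifts behave well away from the boundary of the doubling method goes back to Kudla and Rallis; see \cite{GT,CZ}. The local Langlands correspondence for $H^\pm$ is used to define the factors, so the results depend on the endoscopic classification \cite{Arthur,Ishimoto}; see \cite[\S1.3]{DHKZ} for its status.

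Section 1 recalls the results that are needed, constructs the integral decomposition, and gives a criterion for flatness. Section 2 studies the $\varrho$-part of the Weil representation. In Section 3 the equivalence is proved and compared with that of \cite{TW}, and it is shown that the prime $2$ has to be inverted when $p$ is odd.

\section{Preliminaries}

Let $q$ be the order of the residue field of $F$, and fix a nontrivial additive character $\psi$. Let $\Sigma$ be a set of primes containing $2$ and $p$, and let $R\subset\C$ be the ring of algebraic numbers that are integral outside $\Sigma$. The case described in the introduction is $\Sigma=\{2,p\}$.

\subsection{Groups and Hecke Algebras}\label{groups}

Let $W$ be a symplectic space and $V$ a quadratic space of odd dimension over $F$. Put $G=\ce\Sp(W)$ and $H=\SO(V)$. The letter $\Gamma$ stands for either group, and $\Gamma'$ for the other. The spinor norm is written $\sn$. The quadratic character attached to the signed discriminant of $V$ is written $\chi_V$.

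Representations are smooth, and those of $G$ are genuine. An open pro-$p$ subgroup of $\Gamma$ is \emph{small} if it injects into the linear group. Haar measures give small subgroups a volume in $p^{\Z/2}$, and integrals over $G$ are taken modulo the kernel of the covering. For a coefficient ring $\Lambda$ containing $p^{-1/2}$, let $\HH_\Lambda(\Gamma)$ be the convolution algebra of locally constant, compactly supported functions, antigenuine if $\Gamma=G$. A small subgroup $K$ gives an idempotent $e_K$. The category $\Rep_\Lambda(\Gamma)$ is that of nondegenerate left modules. Through $\gamma\mapsto\gamma^{-1}$, right modules are (antigenuine) representations, and the tensor product over $\HH_\Lambda(\Gamma)$ is the module of $\Gamma$-coinvariants.

An idempotent $e$ in the center of the category has \emph{finite level} if $e\HH=e\HH e_K\HH$ for some small $K$. The depth decomposition \cite[Appendix]{Dat} and the finiteness theorem of \cite{DHKM} give the following.
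\begin{enumerate}
\item[(F)] Let $\OO\subset\C$ be a noetherian ring containing $p^{-1/2}$. Finitely generated $\HH_\OO(H)$-modules are noetherian. A central idempotent over $\OO$ that involves finitely many complex Bernstein blocks of $H$ has finite level.
\end{enumerate}
The analogous statements for $G$ will not be assumed.

\subsection{Weil Representation}

Let $\WW=V\otimes W$, with its self-dual measure. Let $\rho$ be the Schr\"odinger representation on $S(V\otimes Y)$, for a Lagrangian $Y\subset W$, so that $\rho(x)\rho(y)=\psi(\frac12\pair xy)\rho(x+y)$. The same space carries the Weil representation $\omega=\omega_{V,W}$ of $G\times\op{O}(V)$, with $\op{O}(V)$ acting linearly \cite{MVW}. It is defined for even $\dim V$ as well, and it takes orthogonal sums in either variable to tensor products. Put
$$\Omega=\Omega_{V,W}=\omega_{V,W}\otimes(\chi_V\circ\sn),$$
a representation of $G\times H$. Let $\gamma_\psi$ be the genuine character by which the action of the Siegel Levi subgroup in $\omega_{\langle1\rangle,W}$ differs from its natural unitary action on $S(Y)$. Normalized induction from a Levi subgroup $\GL_t\times\Gamma_0$ is written $\tau\rtimes\pi$, with $\tau$ twisted by $\gamma_\psi$ if $\Gamma=G$.

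The formulas of the Schr\"odinger model, including partial Fourier transforms, have coefficients in $\Z[1/2p,\mu_8,\mu_{p^\infty}]$. They define $\Omega_\Lambda$ over any algebra $\Lambda$ over this ring. Integration gives an invariant bilinear pairing $\pair{\;}{\,}$ between $\Omega_\Lambda$ and the representation $\overline\Omega_\Lambda$ attached to $\psi^{-1}$.

Regard $u\otimes v\in\Omega\otimes\overline\Omega$ as the operator $\pair{\,\cdot\,}{v}u$. The Weyl transform $\Phi\mapsto\rho(\Phi)=\int\Phi(x)\rho(x)dx$ is a partial Fourier transform, so it is an isomorphism
$$S(\WW,\Lambda)\cong\Omega_\Lambda\otimes\overline\Omega_\Lambda .$$
Conjugation by $\omega(g)$ corresponds to the linear action of $g$ on $\WW$, and
\begin{equation}\label{trace}
\tr\rho(\Phi)=\Phi(0),\qquad \tr\big(\rho(\Phi)\rho(\Psi)\big)=\int\Phi(x)\Psi(-x)dx.
\end{equation}
If $g-1$ is invertible on $\WW$ and $c(g)=(g+1)(g-1)^{-1}$, then Howe's formula (see \cite{Thomas}) states that
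\begin{equation}\label{howe}
\tr\big(\omega(g)\rho(\Phi)\big)=t(g)\int\psi\big(\tfrac14\pair{c(g)x}{x}\big)\Phi(x)dx,
\end{equation}
where $t(g)$ has absolute value $|\det_\WW(g-1)|^{-1/2}$. For the parity operator $\phi(y)\mapsto\phi(-y)$, which lies over $g=-1$, the constant is $|2|^{-\dim\WW/2}$.

\subsection{Jacquet Modules and Doubling}\label{filtrations}

Suppose that $\dim V=\dim W+1$. Let $P\subset\Gamma$ and $P'\subset\Gamma'$ stabilize isotropic subspaces of dimension $t\geq1$, and let $V_0,W_0$ be obtained by removing $t$ hyperbolic planes. Kudla's filtration (\cite[Theorem 2.8]{Kudla}, \cite[Chapter 3]{MVW}) gives the following.
\begin{enumerate}
\item[(K)] The normalized Jacquet module $r_P\Omega$ contains
$$\mathcal J=\op{Ind}_{P'}^{\Gamma'}\big(C_c^\infty(\GL_t)\otimes\Omega_{V_0,W_0}\big),$$
which is zero if $P'$ does not exist. The two copies of $\GL_t$ act by left and right translation, the one in $G$ twisted by $\gamma_\psi$. The quotient $r_P\Omega/\mathcal J$ has a finite filtration. As a representation of $\GL_t$, each piece is induced from a Levi subgroup with a factor $\GL_s$, $s\geq1$, that acts by an unramified twist of $\chi_V\circ\det$ (times $\gamma_\psi$ if $\Gamma=G$).
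\end{enumerate}
The filtration is obtained by restricting functions in the mixed model to rank strata and evaluating. The computation uses only averages over pro-$p$ groups and the invertibility of $\psi(a)-1$ when $\psi(a)\neq1$. It is therefore valid over the rings $\Lambda$ above and commutes with extension of scalars. Its pieces are modules of Schwartz functions, so they are $\Lambda$-flat.

Next, let $\mathcal D$ be the representation of $\ce\Sp(W\oplus-W)$, if $\Gamma=G$, or of $\SO(V\oplus-V)$, if $\Gamma=H$, unitarily induced from the character $\chi_V\circ\det$ of the Siegel parabolic (times $\gamma_\psi$ in the first case). Restriction to the open dense orbit of $\Gamma\times\Gamma$ makes $\mathcal D$ a space of square-integrable functions on $\Gamma$. Over $\C$, the following is known; see \cite[Proposition 7.2]{GI} and \cite[Lemma 3.1]{GT}.
\begin{enumerate}
\item[(D)] The space $\mathcal D$ is spanned by the matrix coefficients of $\Omega|_\Gamma$, where for $\Gamma=G$ both spaces $V$ with the given dimension and character $\chi_V$ are used. It contains $\HH_\C(\Gamma)$. As a representation of $\Gamma$, the quotient has a finite filtration with pieces of the form $(\chi_V|\cdot|^{t/2}\circ\det_{\GL_t})\rtimes\pi$, with $t\geq1$ and $\pi$ smooth.
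\end{enumerate}

\subsection{Inertial Parameters}

Let $I_\Sigma$ be the largest closed subgroup of the inertia group of $F$ whose pro-order involves only primes in $\Sigma$. Characters of $F^\times$ are viewed as characters of the Weil group. Since $2,p\in\Sigma$, a quadratic character is trivial on $I_\Sigma$ exactly when it is unramified.

An irreducible complex representation $\pi$ of $H$ has a Langlands parameter \cite{Arthur,Ishimoto}, and so does one of $G$, relative to $\psi$ \cite{GS1,GT}. It is a symplectic representation of dimension $\dim V-1$ or $\dim W$, and the packets are finite. Let $\varrho(\pi)$ be its restriction to $I_\Sigma$, and use the same notation for $\GL_t$. The following properties are known.
\begin{enumerate}
\item[(P1)] If $\pi$ is a subquotient of $\tau\rtimes\pi_0$, with all three irreducible, then $\varrho(\pi)=\varrho(\tau)+\varrho(\pi_0)+\varrho(\tau)^\vee$.
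\item[(P2)] For $H$ and a quadratic character $\nu$, one has $\varrho(\sigma\otimes(\nu\circ\sn))=\varrho(\sigma)\otimes\nu$.
\item[(P3)] If $\pi\otimes\sigma$ is an irreducible quotient of $\Omega_{V,W}$, then
$$\varrho(\pi)-\varrho(\sigma)=(\dim W-\dim V+1)\,\chi_V .$$
\item[(P4)] Let $\ell\neq p$, identify $\C$ with $\overline\Q_\ell$, and let $w\in I_\Sigma$. Each coefficient of the characteristic polynomial of $\varrho(\sigma)(w)$, as a function of $\sigma$, is given by an element of the center of $\Rep_{\overline\Z_\ell}(H)$.
\end{enumerate}
For $H$, properties (P1), (P2) and (P4) hold for Fargues--Scholze parameters \cite[Chapter IX]{FS}, the central elements being excursion operators. These parameters are the semisimplifications of the classical ones over every $p$-adic field \cite[\S1.3]{DHKZ}. Property (P3) follows from \cite[Theorems 4.3 and 4.5]{AG} together with Kudla's theorem on supercuspidal supports \cite{Kudla}, which also gives (P1) for $G$.

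By (P1), $\varrho$ is constant on each Bernstein block. Only finitely many blocks have a given $\varrho$. Indeed, packets are finite, and up to unramified twist the Weil group has finitely many irreducible representations of bounded dimension and conductor. Let $e_\varrho=e^\Gamma_\varrho$ be the sum of the central idempotents of these blocks. It is zero if $\varrho$ is a virtual representation that does not occur.

\begin{lemma}\label{match}
If $\varrho-\varrho'=(\dim W-\dim V+1)\chi_V$, then $e^G_\varrho$ and $e^H_{\varrho'}$ act in the same way on $\Omega_{V,W}$.
\end{lemma}

\begin{proof}
Any summand $e^G_{\varrho_1}e^H_{\varrho_2}\Omega$ is unitary of countable dimension. If it is nonzero, disintegrating its completion gives a nonzero map from it to an irreducible representation. By (P3), it therefore vanishes unless $\varrho_1-\varrho_2=\varrho-\varrho'$.
\end{proof}

\begin{prop}\label{integral}
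The idempotent $e_\varrho^\Gamma$ is defined over a number field and preserves $\HH_R(\Gamma)$. Hence $\Rep_\Lambda(\Gamma)=\prod_\varrho\Rep_\Lambda(\Gamma)_\varrho$ for every $R$-algebra $\Lambda$.
\end{prop}

\begin{proof}
For each small $K$, the group $\op{Aut}(\C)$ permutes the finitely many Bernstein blocks with $K$-fixed vectors. Thus $e_\varrho$ has a finite orbit and is defined over a number field.

Let $\Gamma=H$. Fix $K$, a prime $\ell\notin\Sigma$, and any isomorphism $\C\cong\overline\Q_\ell$. If $\varrho'\neq\varrho$, some $w\in I_\Sigma$ has different characteristic polynomials in $\varrho$ and $\varrho'$. The roots are roots of unity of order prime to $\ell$, so the polynomials remain different over $\overline\F_\ell$. By (P4), there is a central element over $\overline\Z_\ell$ that is $1$ on the blocks of $\varrho$ and $0$ on those of $\varrho'$. Multiplying $e_K$ by finitely many such elements gives $e_\varrho e_K$. Hence $e_\varrho e_K$ has values in $R$.

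Let $\Gamma=G$, and take for $V$ the sum of $\langle1\rangle$ and $\dim W$ hyperbolic planes. By Lemma \ref{match} and the first case, $e^G_\varrho$ preserves
$$\Omega_R\cong S(W^{\dim W},R)\otimes\omega_{\langle1\rangle,W},$$
where $G$ acts linearly on the first factor. The orbit of a basis $b$ of $W$ is closed and isomorphic to $\Sp(W)$. Sending $f\otimes\phi$ to the function $g\mapsto f(gb)\,(g^{-1}\phi)(0)$ is therefore a $G$-map from $\Omega_R$ onto $\HH_R(G)$. It commutes with $e^G_\varrho$, which must then preserve $\HH_R(G)$.
\end{proof}

\subsection{Flat Modules}

\begin{prop}\label{flat}
Let $\OO\subset\C$ be a discrete valuation ring containing $\sqrt p$, of residue characteristic $\ell\nmid2p$. Let $e$ be a central idempotent of finite level over $\OO$, and let $M=eM$ be an $\OO$-flat representation of $\Gamma$. Suppose that
\begin{enumerate}[ \mbox{ } 1.]
\item $M$ is flat over $\OO[Q]$ for every finite $\ell$-subgroup $Q$ of $\Gamma$;
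\item $r_PM$ is flat over the Hecke algebra of the Levi factor, for every maximal parabolic subgroup $P$.
\end{enumerate}
Then $M$ is flat over $\HH_\OO(\Gamma)$.
\end{prop}

\begin{proof}
Let $C\subset\Gamma$ be an open compact subgroup and $K$ a small normal subgroup of $C$. A Sylow $\ell$-subgroup of $C/K$ lifts to a subgroup $Q$ of $C$, and $M^K$ is a $Q$-summand of $M$. So $M^K$ is flat over $\OO[C/K]$, and $M$ is flat as a representation of $C$. The chain complex of the barycentrically subdivided building, tensored with $M$, is a finite resolution of $M$ by sums of flat modules $\ind_C^\Gamma M$. Hence the functors $T_i=\op{Tor}_i(-,M)$ vanish for large $i$.

Suppose that $i\geq1$ and $T_{i+1}=0$, so that $T_i$ preserves injections. It suffices to show that $T_i(\sigma)=0$ for every right module $\sigma=\sigma e$, viewed as a representation. Let $\sigma_c$ be the kernel of $\sigma\to\bigoplus_P\op{Ind}_P^\Gamma r_P\sigma$, the sum being over the standard maximal parabolic subgroups. The functor $r_P$ is exact and preserves projectives, so
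$$T_i(\op{Ind}_P^\Gamma\tau)=\op{Tor}_i(\tau,r_PM)=0.$$
Therefore $T_i(\sigma/\sigma_c)=0$.

Each map $r_P\sigma\to r_P\op{Ind}_P^\Gamma r_P\sigma$ is split injective, so the Jacquet modules of $\sigma_c$ vanish. By Harish-Chandra's argument \cite[II.2.7]{Vigneras}, the function $\gamma\mapsto e_K\gamma w$ has compact support for each $w\in\sigma_c$. (The argument uses only the Cartan decomposition and averages over compact unipotent groups.) This gives a $\Gamma$-map from $\sigma_c$ to $\HH_\OO(\Gamma)\otimes_\OO\sigma_c^K$. Its kernel has no $K$-fixed vectors, so it is zero for suitable $K$, as $e$ has finite level. The value of $T_i$ on the target is $\op{Tor}_i^\OO(\sigma_c^K,M)=0$. Thus $T_i(\sigma_c)=0$ as well.
\end{proof}

\section{A Summand of the Weil Representation}\label{summand}

From now on $\dim W=2n$, $\varrho$ is a $2n$-dimensional representation of $I_\Sigma$, and $\chi$ is a character of $F^\times$ with $\chi^2=1$ such that
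\begin{equation}\label{hyp}
\chi|_{I_\Sigma}\text{ does not occur in }\varrho.
\end{equation}
Let $V^\pm$ be the quadratic spaces of dimension $2n+1$ with $\chi_{V^\pm}=\chi$, labelled so that $H^+=\SO(V^+)$ is split, and put $H^-=\SO(V^-)$. The minus sign is omitted if $n=0$.

By Lemma \ref{match}, $e^G_\varrho$ and $e^{H^\pm}_\varrho$ define the same projector $e$ on $\Omega_{V^\pm,W}$. Let $M^\pm$ be its image, and let $N^\pm\subset\overline\Omega_{V^\pm,W}$ be the image of its transpose. Put
$$M=M^+\oplus M^-,\qquad N=N^+\oplus N^-,$$
$$A=e_\varrho\HH(G),\qquad B=e_\varrho\HH(H^+)\times e_\varrho\HH(H^-).$$
A subscript will indicate the coefficients. Irreducible representations of $H^\pm$ are self-dual \cite{MVW}, so $M$ is an $(A,B)$-bimodule and $N$ is a $(B,A)$-bimodule.

\subsection{Matrix Coefficients}

For $u\in M^\pm$ and $v\in N^\pm$ of the same sign, define functions on $G$ and $H^\pm$ by
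$$\alpha(u,v)(g)=\pair{g^{-1}u}{v},\qquad\beta(v,u)(h)=\pair{hu}{v}.$$
Set them equal to zero for opposite signs.

\begin{lemma}\label{coefficients}
These formulas define bimodule maps $\alpha:M\otimes_BN\to A$ and $\beta:N\otimes_AM\to B$ over $R$. Over $\C$, both are surjective.
\end{lemma}

\begin{proof}
By (P1) and \eqref{hyp}, $e_\varrho$ kills every piece of the filtration in (D). Hence $e_\varrho\mathcal D=e_\varrho\HH_\C(\Gamma)$. This gives both the compact support and the surjectivity. If $u$ and $v$ are defined over $R$, the functions have values in $R$.
\end{proof}

The next identity is the local inner product formula of \cite{GI}, in the form used in \cite{MS}. A proof is included because it is essential here that the constant be a unit of $R$.

\begin{prop}\label{associative}
After the Haar measures of $H^\pm$ are multiplied by elements of $p^{\Z/2}$, one has, for all $u,u'\in M$ and $v,v'\in N$,
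$$\alpha(u,v)u'=u\beta(v,u')\qquad\text{and}\qquad v\alpha(u',v')=\beta(v,u')v'.$$
\end{prop}

\begin{proof}
Let $V$ be one of $V^\pm$. Define $\mu:\WW\to\mathfrak{sp}(W)^*$ by $\mu(x)(X)=\frac14\pair{Xx}{x}$. Identify $\WW$ with $\op{Hom}(W,V)$ and $\mathfrak{sp}(W)^*$ with the symmetric forms on $W$, so that $\mu(x)$ is the pullback of the form of $V$. Call $x$ \emph{regular} if $\mu(x)$ is nondegenerate. The regular set has full measure, and $\mu$ is a submersion on it. By Witt's theorem, $H$ acts simply transitively on each regular fiber.

The quotient of the volume forms of $\WW$ and $\mathfrak{sp}(W)^*$ induces on the fiber through $x$ a multiple $j(x)$ of a fixed invariant $F$-rational volume form on $H$. The group $\GL(W)$ multiplies both volume forms by $\det^{2n+1}$, and $H\times\GL(W)$ is transitive on the regular set over $\overline F$. So $j$ is constant. The pushforward of $\Phi(x)dx$ thus has an integrable density $\mu_*\Phi$, with
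\begin{equation}\label{fiber}
\mu_*\Phi(\mu(x))=c_1\int_H\Phi(hx)dh,\qquad c_1\in p^{\Z/2}.
\end{equation}

For $g\in G$ with $g-1$ invertible on $W$, put $X=c(g)\in\mathfrak{sp}(W)$. By \eqref{howe} and its adjoint,
$$\tr\big(\omega(g)\rho(\Psi)\big)=t(g)\,\widehat{\mu_*\Psi}(X),\qquad
\tr\big(\omega(g)^{-1}\rho(\Phi)\big)=\overline{t(g)}\,\widehat{\mu_*\Phi}(-X),$$
where the hat is the Fourier transform. Here $|t(g)|^2=|\det a|^{2n+1}$, for $a=(g-1)^{-1}\in\GL(W)$. The derivative of $c$ at $g$ in the direction $gZ$ is $2a^*Za$, where $a^*$ is the adjoint of $a$. The map $Z\mapsto a^*Za$ has determinant $(\det a)^{2n+1}$ on $\mathfrak{sp}(W)$. Hence
$$|t(g)|^2dg=c_2\,dX,\qquad c_2\in p^{\Z/2}.$$
Matrix coefficients of $\omega$ are square-integrable on $G$ by (D). It follows that $\mu_*\Phi$ is square-integrable for every $\Phi\in S(\WW)$.

Now let $\rho(\Phi)=u\otimes v$ and $\rho(\Psi)=u'\otimes v'$, with all four vectors of the same sign. Plancherel's formula, \eqref{fiber} and \eqref{trace} give
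\begin{align*}
\int_G\pair{g^{-1}u}{v}\pair{gu'}{v'}dg
&=c_2\int\mu_*\Phi\cdot\mu_*\Psi\\
&=c_1c_2\int_H\int_\WW\Phi(hx)\Psi(-x)\,dx\,dh\\
&=c_1c_2\int_H\pair{hu'}{v}\pair{h^{-1}u}{v'}dh.
\end{align*}
The double integral converges absolutely, since $\mu_*|\Phi|$ and $\mu_*|\Psi|$ are square-integrable. If instead $u,v$ have one sign and $u',v'$ the other, the first equality holds up to the phases of the two factors $t(g)$. These phases differ by a constant: the two spaces have the same dimension and discriminant, so the Weil indices that make up $t(g)$ \cite{Thomas} differ by a power of the ratio of the Hasse invariants depending only on $\dim W$. In this case the integral vanishes, because a nondegenerate form on $W$ embeds in only one of $V^\pm$.

Absorb $c_1c_2$ into $dh$. The formula obtained is the first identity of the proposition paired with $v'$, and also the second paired with $u$.
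\end{proof}

Thus $(A,B,M,N,\alpha,\beta)$ is a Morita context of rings with local units. As for unital rings, if $\alpha$ and $\beta$ are surjective, they are bijective and $M\otimes_B-$ is an equivalence. By Lemma \ref{coefficients}, this is the case over $\C$. In particular, $A_\C$ and $B_\C$ act faithfully on $M_\C$. For small $K\subset G$, the module $e_KM_\C$ is finitely generated and projective over $B_\C$, and $\beta$ identifies its dual with $N_\C e_K$. The same holds with the roles of the two algebras exchanged.

\subsection{Finite Subgroups}\label{finite}

Choose a number field $L$ over which the finitely many idempotents $e_{\varrho'}$ with $\varrho'\subset\varrho$ are defined, for the groups of all ranks up to $n$. Everything above is defined over
$$R_0=R\cap L(\mu_8,\mu_{p^\infty}).$$
Let $\OO$ be the localization of $R_0$ at a nonzero prime, with residue field $k$ of characteristic $\ell\notin\Sigma$. It is a discrete valuation ring, since $L(\mu_8,\mu_{p^\infty})/L$ is unramified at $\ell$.

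\begin{lemma}\label{higman}
Let $V=V^\pm$, and let $Q$ be a finite $\ell$-subgroup of $\Gamma=G$ or $H^\pm$. Then $M^\pm_\OO$ is flat over $\OO[Q]$.
\end{lemma}

\begin{proof}
As $M^\pm_\OO$ is $\OO$-flat, it suffices to show that $M^\pm_k$ is flat over $k[Q]$. Let $\cS=S(\WW,k)=\Omega_k\otimes\overline\Omega_k$. Let $Q$ act on $\cS$ by conjugation, and let $\Gamma'$, and with it $e=e^{\Gamma'}_\varrho$, act through the first factor. These actions commute.

Let $g\in Q$ have order $\ell$, and put $T=1+g+\dots+g^{\ell-1}$. The main claim is that
\begin{equation}\label{tate}
e\cdot(\cS^g/T\cS)=0.
\end{equation}
Write $V=V^g\perp V_1$ if $\Gamma=H^\pm$, and $W=W^g\perp W_1$ if $\Gamma=G$. Correspondingly, $\WW=\WW^g\perp\WW_1$ and $\cS=\cS_0\otimes\cS_1$. As representations of $\Gamma'$, one has $\Omega=\Omega_0\otimes\omega_1$, where $\Omega_0$ is $\Omega_{V^g,W}$ or $\Omega_{V,W^g}$, and $\omega_1$ is $\omega_{V_1,W}$ or $\omega_{V,W_1}$.

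The element $g$ acts trivially on $\cS_0$ and freely on $\WW_1\smallsetminus\{0\}$. So evaluation at $0$, which is the trace, identifies $\cS_1^g/T\cS_1$ with $k$. The group $\Gamma'$ acts on this line by a character $\eta$. Therefore $\cS^g/T\cS$ is a sum of copies of $\Omega_{0,k}\otimes\eta$. There are two cases.
\begin{enumerate}[ \mbox{ } 1.]
\item Let $\Gamma'=G$. This group is perfect, so $\eta=1$. Over the unramified extension $F(\mu_\ell)$, the eigenspaces of $g$ on $V_1$ are isotropic and paired in duality, so $V_1$ becomes hyperbolic. Hence $\chi_{V^g}$ agrees with $\chi$ on $I_\Sigma$. Since $\dim V^g<2n+1$, Lemma \ref{match} and \eqref{hyp} give $e\Omega_0=0$.
\item Let $\Gamma'=H^\pm$. The character $\eta$ is defined on all of $\op{O}(V)$. Let $r$ be the reflection in a vector $y$ with $(y,y)=a$. It acts by parity on the factor of $\omega_1$ attached to $y\otimes W_1$, and trivially on the other factor. Let $2m=\dim W_1$, and let $L_1\subset W_1$ be a $g$-stable lattice. Applying \eqref{howe} to the characteristic function of $y\otimes L_1$ gives
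$$\eta(r)=|2|^{-m}\vol(L_1)\,|a|^{m}\quad\text{in }k.$$
The left side is $\pm1$ and is unchanged when $y$ is scaled. So $a\mapsto|a|^m$ is the reduction of an unramified character $\nu$ with $\nu^2=1$, and $\eta=\nu\circ\sn$ on $H^\pm$. Since $\dim W^g<2n$, Lemma \ref{match} and \eqref{hyp} give $e\Omega_0=0$. By (P2), $e$ also kills $\Omega_0\otimes(\nu\circ\sn)$.
\end{enumerate}
In both cases the vanishing passes from $\C$ to $\OO$ and then to $k$. This proves \eqref{tate}.

By \eqref{tate}, a $Q$-invariant function in $e\cS$ lies in $T\cS$, and so vanishes on $\WW^g$, for every $g$ of order $\ell$. Thus $Q$ acts freely on its support, and it has the form $\sum_{x\in Q}x\cdot\Psi$ with $\Psi\in\cS$.

Let $M_0\subset M^\pm_k$ be a finite-dimensional $Q$-submodule. Let $\Phi$ be the characteristic function, divided by the volume, of a $Q$-stable lattice so small that $\rho(\Phi)$ is the identity on $M_0$. Applying the last paragraph to $e\Phi$ shows that the inclusion $M_0\to M^\pm_k$ is the sum of the $Q$-conjugates of a linear map. By Higman's criterion, it factors through a free module of finite rank. As this holds for every $M_0$, the module $M_k^\pm$ is flat.
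\end{proof}

\section{A Shimura Correspondence for $\ce\Sp_{2\lowercase{n}}(F)$}

\subsection{Morita Equivalence}

The notation of Section \ref{summand} remains in force.

\begin{prop}\label{local}
Over the ring $\OO$ of Section \ref{finite}, the module $M$ is flat over $A$ and over $B$, and the maps $\alpha$ and $\beta$ are surjective.
\end{prop}

\begin{proof}
The proof is by induction on $n$, the case $n=0$ being trivial. Coefficients are in $\OO$ unless indicated.

First, consider the Jacquet modules. Let $P$ be a maximal parabolic subgroup of $\Gamma=G$ or $H^\pm$. By (K), (P1) and \eqref{hyp}, the summand $r_PM^\pm$ of $r_P\Omega$ maps to zero in $r_P\Omega/\mathcal J$ over $\C$. The same holds over $\OO$, since this quotient is torsion-free. By (P1) again, $r_PM^\pm$ is then a summand of
$$\op{Ind}_{P'}^{\Gamma'}\big(C_c^\infty(\GL_t)\otimes M'\big),\qquad M'=\bigoplus_{\varrho'\subset\varrho}e_{\varrho'}\Omega_{V_0,W_0}.$$
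Each $\varrho'$ satisfies \eqref{hyp}. By induction, $C_c^\infty(\GL_t)\otimes M'$ is flat for the Levi factor of $P$. The invariants of the induced module under a small subgroup of $\Gamma'$ form a finite sum of summands of this module. So $r_PM^\pm$ is flat.

Together with Lemma \ref{higman}, this verifies conditions 1 and 2 of Proposition \ref{flat} for both groups. For $H^\pm$, the idempotent has finite level by (F). Hence $M$ is flat over $B$.

Next, consider $\alpha$. Let $K\subset G$ be small. By the complex case, there are $v_1,\dots,v_r\in N$ such that $u\mapsto(\beta(v_i,u))_i$ is injective on $e_KM$. The image lies in a finitely generated $B$-module, since the $v_i$ are smooth. By (F), $e_KM$ is finitely presented. Being flat, it is projective.

Any $B$-map $e_KM\to B$ has the form $\beta(v,\cdot)$ with $v\in N_\C e_K$. Evaluating at the identities of $H^\pm$ shows that $v$ pairs into $\OO$ with $e_KM^\pm$, hence with all $\OO$-valued Schwartz functions. So $v$ has values in $\OO$, that is, $v\in N$. A dual basis of $e_KM$ therefore consists of elements $u_j\in e_KM$ and $v_j\in Ne_K$, and
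$$u=\sum_ju_j\beta(v_j,u)=\sum_j\alpha(u_j,v_j)u\qquad\text{for }u\in e_KM.$$
Since $A$ acts faithfully, $\sum_j\alpha(u_j,v_j)=e_\varrho e_K$. Thus $\alpha$ is surjective.

The finiteness properties can now be carried over to $A$. For $v\in Ne_K$ one has $v=\sum_j\beta(v,u_j)v_j$, so $Ne_K$ is a noetherian $B$-module. A left ideal $\mathfrak a\subset Ae_K$ is determined by the submodule $N\mathfrak a$ of $Ne_K$, because $\alpha(M,N\mathfrak a)=\mathfrak a$. Hence finitely generated left $A$-modules are noetherian. Similarly, a two-sided ideal $\mathfrak a$ of $A$ is determined by the ideal $\mathfrak b=\beta(N\mathfrak a,M)$ of $B$, because $\alpha(M\mathfrak b,N)=\mathfrak a$. By (F), the ideals of $B$ satisfy the ascending chain condition. So the ideals $Ae_KA$, whose union is $A$, stabilize, and $e^G_\varrho$ has finite level.

Proposition \ref{flat} now shows that $M$ is flat over $A$, and the argument given for $\alpha$ applies with the two sides exchanged. For small $K'\subset H^\pm$, the module $M^\pm e_{K'}$ embeds in a finitely generated $A$-module, so it is finitely presented and projective. Its maps to $A$ have the form $\alpha(\cdot,v)$ with $v\in e_{K'}N^\pm$. A dual basis gives $e_\varrho e_{K'}=\sum_j\beta(v_j,u_j)$. Thus $\beta$ is surjective.
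\end{proof}

For representations $\sigma^\pm$ of $H^\pm$, define
$$\Theta_\chi(\sigma^+,\sigma^-)=(\Omega_{V^+,W}\otimes\sigma^+)_{H^+}\oplus(\Omega_{V^-,W}\otimes\sigma^-)_{H^-}.$$

\begin{theorem}\label{main}
Let $F$ be any finite extension of $\Q_p$ and $\Lambda$ any commutative $R$-algebra. Let $\varrho$ be a $2n$-dimensional representation of $I_\Sigma$, and let $\chi$ be a character of $F^\times$ with $\chi^2=1$ whose restriction to $I_\Sigma$ does not occur in $\varrho$. Then $\Theta_\chi$ is an equivalence of categories
$$\Rep_\Lambda(H^+)_\varrho\times\Rep_\Lambda(H^-)_\varrho\longrightarrow\Rep_\Lambda\big(\ce\Sp_{2n}(F)\big)_\varrho .$$
It commutes with parabolic induction, in the sense that
$$e_\varrho\Theta_\chi(\tau\rtimes\sigma)\cong e_\varrho(\tau\rtimes\Theta_\chi\sigma),$$
naturally in $\tau$ and $\sigma$.
\end{theorem}

\begin{proof}
Over $R_0$, the cokernels of $\alpha$ and $\beta$ vanish at the zero ideal by Lemma \ref{coefficients}, and at every other prime by Proposition \ref{local}. So $\alpha$ and $\beta$ are surjective over $R_0$, and hence over $\Lambda$. On the factor $\varrho$, the functor $\Theta_\chi$ is $M\otimes_B-$, which is therefore an equivalence.

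Let $P\subset H^\pm$ be a maximal parabolic subgroup. It was shown above that $r_PM^\pm\subset\mathcal J$, so $r_PM^\pm=e^G_\varrho\mathcal J$. Now $e_\varrho\Theta_\chi(\tau\rtimes\sigma)$ is the module of coinvariants of $r_PM^\pm\otimes\tau\otimes\sigma$ under the Levi factor. By (K), the coinvariants of $\mathcal J\otimes\tau\otimes\sigma$ are $\tau\rtimes\Theta_\chi\sigma$.
\end{proof}

Taking $\Lambda=\overline\Z_\ell$ and $\overline\F_\ell$ for $\ell\notin\Sigma$, one obtains a bijection between the irreducible modular representations in these factors. It preserves extension groups and decomposition numbers.

\begin{corollary}
Let $\Sigma=\{2,p\}$, so that $R=\overline\Z[1/2p]$.
\begin{enumerate}[ \mbox{ } 1.]
\item If $n<2/|2|_F$, and in particular if $[F:\Q_2]=d$ and $n<2^{d+1}$, then
$$\Rep_\Lambda(H^+)\times\Rep_\Lambda(H^-)\cong\Rep_\Lambda\big(\ce\Sp_{2n}(F)\big).$$
\item For all $F$ and $n$, the theorem applies to the trivial parameter $\varrho$. Its factors contain the Iwahori-spherical representations of $H^\pm$ and the even and odd parts of $\omega_{\langle1\rangle,W}$.
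\item For $p=2$ and all $n$, the theorem applies to every $\varrho$ that is trivial on the ramification group of upper index $2\op{val}_F(2)$.
\end{enumerate}
\end{corollary}

\begin{proof}
There are $4/|2|_F$ characters $\chi$ with $\chi^2=1$, and they have $2/|2|_F$ distinct restrictions to $I_\Sigma$. Each has even multiplicity in a symplectic representation. If $n<2/|2|_F$, every $\varrho$ therefore omits one of them, which gives the first part. For the second, take any ramified $\chi$; the Weil representations have trivial parameter by (P3). For the third, take the character of $F(\sqrt\varpi)$ for a uniformizer $\varpi$. Its conductor is $2\op{val}_F(2)+1$.
\end{proof}

\subsection{Hecke Algebra}

Let $\varrho$ be trivial, let $\chi$ be ramified, and let $\mathcal I$ be an Iwahori subgroup of $H^\pm$. The functor $\Theta_\chi$ takes $\ind_{\mathcal I}^{H^\pm}\Lambda$ to the coinvariants $(\Omega_\Lambda)_{\mathcal I}$. By Theorem \ref{main}, the Iwahori-Hecke algebra of $H^\pm$ over $\Lambda$ is the full algebra of $G$-endomorphisms of $(\Omega_\Lambda)_{\mathcal I}$. For $H^+$ and $\Lambda=\C$, this is the known isomorphism, in the following sense.

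\begin{prop}
Let $\Lambda=\C$, and choose $\psi$ so that $\omega_{\langle1\rangle,W}$ is the Weil representation used in \cite{TW}. On the Iwahori block of $H^+$, the functor $\Theta_\chi$ is isomorphic to the equivalence given by the Hecke algebra isomorphism of \cite{TW}. In particular, $\Omega_{\mathcal I}$ is the representation compactly induced from the even type, compatibly with the actions of the two Hecke algebras.
\end{prop}

\begin{proof}
Let $X$ be the cocharacter lattice of the split torus $\GL_1^n$. Let $\Pi$ and $\ce\Pi$ be the representations of $H^+$ and $G$ parabolically induced from $\C[X]$. They are projective generators of the Iwahori block and of the block of the even Weil representation. Theorem \ref{main} gives a $\C[X]$-linear isomorphism $\Theta_\chi\Pi\cong\ce\Pi$. The equivalence of \cite{TW} also commutes with normalized parabolic induction \cite[Theorem 1.1]{CL1}, so it has the same property. The two equivalences thus differ by an automorphism $\vartheta$ of $\mathcal E=\op{End}(\Pi)$ that fixes $\C[X]$ pointwise. It suffices to show that $\vartheta$ is inner.

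The algebra $\mathcal E$ is the Iwahori-Hecke algebra in Bernstein's presentation \cite{HKP}. It is free over $\C[X]=\bigoplus\C\theta_x$ with basis $T_w$. For a simple root $a$ with reflection $s$, the element
$$\iota_s=(1-\theta_{-a^\vee})T_s-(q-1)$$
satisfies $\iota_s\theta_x=\theta_{sx}\iota_s$. Over the fraction field of $\C[X]$, every element with this property is a multiple of $\iota_s$. Since the coefficient of $1$ in $\iota_s$ is a unit, the elements of $\mathcal E$ with this property form $\C[X]\iota_s$. Hence $\vartheta(\iota_s)=z\theta_y\iota_s$ for some $z\in\C^\times$ and $y\in X$.

Comparing coefficients of $1$ shows that $1-\theta_{-a^\vee}$ divides $1-z\theta_y$. So $z=1$ and $y=m_aa^\vee$ for an integer $m_a$. As $H^+$ is adjoint, there is $x\in X$ with $\pair ax=m_a$ for all simple $a$. Conjugation by $\theta_x$ agrees with $\vartheta$ on $\C[X]$ and on each $\iota_s$, hence on each $T_s$.
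\end{proof}

\subsection{Coefficients of Characteristic Two}

In characteristic $2$, a genuine representation of $G$ is simply a representation of $\Sp(W)$. The theorem then fails, whatever functor is used.

\begin{prop}
Let $p$ be odd, $n\geq1$, and $k=\overline\F_2$. No direct factor of $\Rep_k(H^+)$ containing the trivial representation is $k$-linearly equivalent to a direct factor of $\Rep_k(\Sp(W))$.
\end{prop}

\begin{proof}
Let $r\geq1$ be the largest rank of an elementary abelian $2$-subgroup of a finite group. By \cite{Quillen}, its cohomology in degree $i$, with coefficients in a finite-dimensional $k$-module, has dimension $O(i^{r-1})$. For trivial coefficients the dimension is not $O(i^{r-2})$.

An irreducible representation $\pi$ of $\Sp(W)$ is admissible \cite[II.2.8]{Vigneras}. It has a finite resolution by finite sums of representations compactly induced from finite-dimensional representations of open compact subgroups \cite[Theorem 2.4]{MeS}. Commuting involutions split $W$ into at most $n$ symplectic eigenspaces, so these subgroups, and their quotients by normal pro-$p$ subgroups, have $r\leq n$. Hence $\dim\op{Ext}^i(\pi,\pi)=O(i^{n-1})$.

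Scale $V^+$ so that it contains a self-dual lattice. Triangulate the building of $H^+$ by the chains of lattices $\mathcal L$ with $\varpi\mathcal L^\vee\subset\mathcal L\subset\mathcal L^\vee$. Modulo a pro-$p$ group, the stabilizer of a $j$-simplex embeds in a finite group
$$\GL_{t_1}\times\dots\times\GL_{t_j}\times\op{S}(\op{O}_b\times\op{O}_{b'}),\qquad b+b'+2\textstyle\sum t_i=2n+1,$$
with all $t_i\geq1$. It has $r\leq2n-j$. The stabilizer of a self-dual lattice has quotient $\SO_{2n+1}(\F_q)$, with $r=2n$. The spectral sequence of the action shows that $\dim\op{Ext}^i_{H^+}(k,k)$ is not $O(i^{2n-2})$, and so not $O(i^{n-1})$.
\end{proof}

As a final remark, hypothesis \eqref{hyp} cannot be dropped for the functor $\Theta_\chi$, as the Steinberg representation of $\SO_3$ shows for $\chi=1$. If $\varrho$ contains every quadratic character, which requires $n\geq2/|2|_F$, the two sides of Theorem \ref{main} are still matched over $\C$ by \cite{HW}. Whether they are equivalent over $\overline\Z[1/2p]$ is left open.

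\end{document}
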